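\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
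\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cay}{cay}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Codimension one systoles of congruence hyperbolic manifolds via the Weil representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov asked how the higher systoles of a compact arithmetic manifold grow along congruence coverings. For hyperbolic manifolds they are known to lie between two powers of the volume. We solve this problem for the homological systole of codimension one on the principal congruence coverings of compact congruence hyperbolic $n$-manifolds defined by quadratic forms, for every $n\geq 4$. For all but finitely many levels, each homologically non-trivial integral $(n-1)$-cycle of least volume is an embedded totally geodesic hypersurface. The growth exponent of the systole with respect to the volume is $(n-1)/(n+1)$. The proof rests on an uncertainty principle for matrix coefficients of finite Weil representations, together with a description of the functions that nearly attain it.
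\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed oriented Riemannian manifold of dimension $n$. Following Berger, its homological $k$-systole is
\[
\sys_k(M)=\inf\{\mass(\Sigma):\ \Sigma \text{ an integral $k$-cycle},\ [\Sigma]\neq 0 \text{ in } H_k(M,\Z)\},
\]
where the mass $\mass(\Sigma)$ is the $k$-volume counted with multiplicity.

We study the following classical family of manifolds. Let $F\subset\R$ be a totally real number field different from $\Q$, with ring of integers $\cO$. Let $V$ be a quadratic space over $F$ which has signature $(n,1)$ at the given real place and is positive definite at the others, and let $L\subset V$ be an integral $\cO$-lattice. We fix a congruence subgroup $\Gamma$ of $\SO(L)\cap\SO_0(n,1)$, and for a non-zero ideal $\fa\subset\cO$ we put
\[
\Gamma(\fa)=\ker\big(\Gamma\to\GL(L/\fa L)\big),\qquad M_\fa=\Gamma(\fa)\backslash\Hy^n .
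\]
If the norm $\Nm(\fa)$ is large, then $M_\fa$ is a closed oriented hyperbolic manifold. For even $n$, every cocompact arithmetic lattice in $\SO_0(n,1)$ is commensurable with a conjugate of such a group $\Gamma$.

The length of a shortest closed geodesic in $M_\fa$ grows logarithmically in the volume. For congruence subgroups of spin groups the optimal constant is $8/(n(n+1))$, by work of Murillo and D\'oria--Murillo \cite{Mur19}. The corresponding question for systoles of higher dimension was raised by Gromov \cite[pp.~338--339]{Gro96}. Guth and Lubotzky \cite{GL14} observed that a theorem of Anderson \cite{And82} on minimal varieties turns the logarithmic bound into a lower bound by a power of the volume. Belolipetsky and Weinberger \cite{BW24} studied absolute and homological systoles for arbitrary compact arithmetic locally symmetric spaces, and proved power bounds in all dimensions above the real rank.

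In codimension one, these results leave a wide gap. Millson \cite{Mil76} constructed non-separating totally geodesic hypersurfaces, which give the upper exponent $(n-1)/(n+1)$. Anderson's theorem, even combined with Murillo's constant, gives the lower exponent $4(n-2)/(n(n+1))$. The first number tends to $1$ and the second to $0$ as $n$ grows. Our aim is to close this gap by identifying the extremal cycles themselves.

\begin{theorem}\label{thm:main}
Let $n\geq4$. For all but finitely many ideals $\fa$, every homologically non-trivial integral $(n-1)$-cycle in $M_\fa$ of mass $\sys_{n-1}(M_\fa)$ is a connected embedded totally geodesic hypersurface with multiplicity one.
\end{theorem}

There is no restriction on the factorization of $\fa$. In particular, the theorem covers prime levels as well as the towers $(M_{\fp^k})_{k\geq1}$. Since volumes of totally geodesic hypersurfaces are easy to estimate, we obtain the order of the systole.

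\begin{theorem}\label{thm:growth}
Let $n\geq4$. There is a constant $C>0$ such that
\[
C^{-1}\,\frac{\vol(M_\fa)}{\Nm(\fa)^n}\leq \sys_{n-1}(M_\fa)\leq C\,\frac{\vol(M_\fa)}{\Nm(\fa)^n}
\]
for all but finitely many $\fa$. Hence $\sys_{n-1}(M_\fa)=\vol(M_\fa)^{\frac{n-1}{n+1}+o(1)}$ as $\Nm(\fa)\to\infty$. If $\fa$ runs through prime powers, the systole is comparable to $\vol(M_\fa)^{\frac{n-1}{n+1}}$.
\end{theorem}

For example, the four-manifolds of \cite{GL14}, which come from the form $x_1^2+\dots+x_4^2-\sqrt2\,x_0^2$, satisfy $\sys_3=\vol^{3/5+o(1)}$.

The method also describes all homology classes somewhat above the systole. We write $\mass(a)$ for the least mass of an integral cycle in the class $a$, and $|H|$ for the volume of a hypersurface $H$.

\begin{theorem}\label{thm:classes}
Let $n\geq4$ and $\eps>0$. There is $\delta>0$ such that, for all but finitely many $\fa$, every class $a\in H_{n-1}(M_\fa,\Z)$ with $\mass(a)\leq\sys_{n-1}(M_\fa)^{1+\delta}$ can be written as
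\[
a=\sum_i j_i[H_i]\qquad\text{with}\qquad \sum_i|j_i|\,|H_i|\leq(1+\eps)\,\mass(a),
\]
where the $j_i$ are integers and each $H_i$ is an embedded totally geodesic hypersurface.
\end{theorem}

Kudla and Millson \cite{KM90} showed that the classes of totally geodesic hypersurfaces are the Fourier coefficients of a theta series. Bergeron, Millson and Moeglin \cite{BMM17} proved that the associated theta lift is onto for $n\geq4$, so that these classes span the homology over $\Q$. This says nothing about volumes, since a short integral class might be a rational combination of very many large hypersurfaces. We use it only to see which representations of the covering group occur in cohomology. The argument then has three steps.

\begin{enumerate}
\item The relevant functions on the covering group are matrix coefficients of a finite Weil representation. We show that they cannot concentrate on sets of density much below $\Nm(\fa)^{-n}$, and that near this threshold they concentrate on a coset of the stabilizer of a vector modulo a large divisor of $\fa$.
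\item By the spectral gap, the harmonic form dual to a small cycle concentrates on a small set, so the first step applies to it. A count of lattice points then shows that much of its energy lies near a family of well separated totally geodesic hypersurfaces.
\item A harmonic form can concentrate in this way only if the cycle crosses almost all normal geodesics of one of these hypersurfaces. Orthogonal projection then bounds the mass of the cycle from below, with equality only for the hypersurface itself.
\end{enumerate}

The first step starts from the uncertainty principle of Donoho and Stark \cite{DS89}. Its conclusion resembles the structure theorems for non-expanding sets in \cite{KMS23,EKL22}, but here the dimension is fixed, the ring grows, and the exact power of its order is needed. Comparisons between least area and harmonic norms go back to \cite{BSV16,BD17}, and the counting in the second step is in the tradition of Sarnak and Xue \cite{SX91}.

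The paper is arranged as follows. Section~\ref{sec:prelim} collects the results that we quote and estimates the volumes of totally geodesic hypersurfaces. Section~\ref{sec:uncertainty} proves the uncertainty principle on the additive group of alternating forms, and Section~\ref{sec:group} transfers it to the covering group. In Section~\ref{sec:harmonic} we locate the harmonic form dual to a small cycle. The three theorems are proved in Section~\ref{sec:systoles}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

From now on $n\geq4$. We abbreviate
\[
N=n+1,\qquad q=\Nm(\fa),\qquad M=M_\fa,\qquad G=\Gamma/\Gamma(\fa),\qquad v_\fa=\vol(M)/q^n .
\]
We work along an arbitrary sequence of ideals with $q\to\infty$ and discard finitely many terms when convenient. All auxiliary data may vary along the sequence. We write $X\ll Y$ if $X\leq CY$ with $C$ depending only on $L$ and $\Gamma$, and
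\[
X\lesssim Y\quad\text{if}\quad X\leq q^{o(1)}Y .
\]
The divisor bound gives $\prod_{\fp^k\|\fa}C(k+1)^C\lesssim1$ for each fixed $C$.

The space $V$ is anisotropic and $\Gamma$ is cocompact. So the number of $\gamma\in\Gamma$ that move a point of $\Hy^n$ by a bounded distance is bounded, uniformly in the point. The injectivity radius of $M$ tends to infinity.

\subsection{Totally geodesic hypersurfaces}

A vector $x\in L$ with $(x,x)>0$ defines an oriented hyperplane $D_x=x^\perp\cap\Hy^n$ and a closed connected immersed hypersurface $H_x=\Gamma(\fa)_x\backslash D_x$ of $M$. Subscripts on groups denote stabilizers. The \emph{tube of radius $T$} around $H=H_x$ is $H\times(-T,T)$ with the metric $dr^2+\cosh^2(r)\,g_H$, mapped to $M$ by the normal exponential map.

We quote two results from the theory of automorphic forms.

\begin{theorem}[{\cite[Theorem 1.5]{BMM17}}]\label{thm:BMM}
For $n\geq4$, the space $H^1(M,\Q)$ is spanned by the Poincar\'e duals of the hypersurfaces $H_x$.
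\end{theorem}

This theorem, and with it our results, relies on Arthur's endoscopic classification. For the status of the hypotheses made there we refer to \cite{BMM17} and to the recent preprint \cite{Hal26}.

\begin{theorem}[\cite{BS91}]
Let $X$ be the quotient of $\Hy^m$, $m\geq3$, by a congruence subgroup of the special orthogonal group of a quadratic form over a totally real field, of signature $(m,1)$ at one real place and definite at the others. Then $\lambda_1(X)\geq(2m-3)/4$.
\end{theorem}

This applies to $X=M$ and to every $X=H_x$. By Buser's inequality \cite{Bus82}, the Cheeger constants of these manifolds are bounded below as well. Thus, if $\bar\varphi$ is the mean or a median of $\varphi$, then
\begin{equation}\label{eq:poincare}
\|\varphi-\bar\varphi\|_{L^2(X)}\ll\|d\varphi\|_{L^2(X)},\qquad \|\varphi-\bar\varphi\|_{L^1(X)}\ll|D\varphi|(X),
\end{equation}
for Lipschitz functions and for functions of bounded variation, respectively.

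\begin{lemma}\label{lem:separation}
\begin{enumerate}
\item Let $x\neq x'$ be vectors of $L$ with $(x,x)=(x',x')>0$ and $x\equiv x'\bmod\fd L$. If $\Nm(\fd)^2/\Nm((x,x))$ is sufficiently large, then
\[
\cosh\dist(D_x,D_{x'})\gg\Nm(\fd)^2/\Nm((x,x)).
\]
\item If $H_x$ has an embedded tube of sufficiently large radius, then $[H_x]\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $(x-x',x-x')$ is a non-zero element of $\fd^2$. Its quotient by $(x,x)$ equals $2-2(x,x')/(x,x)$ and lies in $[0,4]$ at each definite place. Taking norms gives (1), since $|(x,x')|/(x,x)$ is the hyperbolic cosine of the distance whenever it exceeds $1$.

If an embedded $H_x$ is null-homologous, it separates $M$, and each side contains half of the tube. For a large radius this contradicts the second inequality in \eqref{eq:poincare}, applied to the indicator function of one side.
\end{proof}

\subsection{The local groups}

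We call a prime $\fp$ \emph{good} if it divides neither $2$ nor the level of $\Gamma$, if $L_\fp$ is unimodular, and if $\Nm(\fp)$ exceeds a sufficiently large constant. Then we let $K_\fp$ be the kernel of the spinor norm on $\SO(L_\fp)$, which has index two. At the finitely many \emph{bad} primes we let $K_\fp$ be a principal congruence subgroup of $\SO(L_\fp)$. We take it so small that the spinor norm is trivial on it, and that every element of $\SO(L)\cap\SO_0(n,1)$ lying in $K=\prod K_\fp$ belongs to $\Gamma$. Let $K_\fp(j)$ be the group of elements of $K_\fp$ congruent to $1$ modulo $\fp^j$.

The spinor norm takes finitely many values on $\Gamma$, so $\Gamma\cap K$ has finite index in $\Gamma$. Strong approximation for the spin groups of $V$ and of $x^\perp$ \cite[Theorem 7.12]{PR94} now gives two facts about subgroups of $\GL(L/\fa L)$:
\begin{itemize}
\item $G$ contains the image of $K$ with bounded index;
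\item for $(x,x)>0$, the image of $\Gamma_x$ contains the image of $K_x=\prod K_{\fp,x}$.
\end{itemize}
In particular,
\begin{equation}\label{eq:volume}
\vol(M)\asymp|G|=q^{n(n+1)/2+o(1)},
\end{equation}
and $|G|\asymp q^{n(n+1)/2}$ if $\fa$ is a prime power.

The Cayley transform of a skew-adjoint endomorphism $A$ of $V_\fp$ is $\cay(A)=(1+A)(1-A)^{-1}$. When defined, it lies in $\SO(V_\fp)$ and satisfies
\begin{equation}\label{eq:cayley}
\cay(A)(u-Au)=u+Au .
\end{equation}

\begin{lemma}\label{lem:lifting}
There are integers $e_\fp\geq0$, zero for good $\fp$, with the following property. If $j\geq1$ and $x,y\in L_\fp$ are primitive with $(x,x)=(y,y)$ and $x\equiv y\bmod\fp^{j+e_\fp}$, then $y\in K_\fp(j)x$.
\end{lemma}

\begin{proof}
Put $u=x+y$ and choose $w$ with $(u,w)=1$. We can take $w$ integral if $\fp$ is good, and of bounded denominator if $\fp$ is bad and $e_\fp$ is large. The skew-adjoint map $A=(w,\cdot)(y-x)-(y-x,\cdot)w$ satisfies $Au=y-x$. Hence $\cay(A)\in K_\fp(j)$ maps $x$ to $y$ by \eqref{eq:cayley}.
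\end{proof}

\begin{lemma}\label{lem:volumes}
We have $|H_x|\gg v_\fa$ uniformly in $x$, and $\sys_{n-1}(M)\ll v_\fa$.
\end{lemma}

\begin{proof}
The volume $|H_x|$ is the product of $\vol(\Gamma_x\backslash D_x)\gg1$ and the order of the image of $\Gamma_x$ in $G$. Let $\fp^k\|\fa$, and scale $x$ to be primitive in $L_\fp$. By Lemma~\ref{lem:lifting}, the index of $K_{\fp,x}K_\fp(k)$ in $K_\fp$ is at most the number of classes modulo $\fp^{k+e_\fp}$ of primitive vectors of norm $(x,x)$. By Hensel's lemma this number is $\ll\Nm(\fp)^{kn}$. For good $\fp$ it equals
\[
\big(1+O(\Nm(\fp)^{-2})\big)\Nm(\fp)^{kn},
\]
by the usual count of points on a quadric in $N\geq5$ variables over a finite field. The product of these bounds is $\ll q^n$, which proves the first claim.

Now fix $x$. For good $\fp\nmid(x,x)$, the group $K_\fp$ is transitive on the vectors of $L_\fp$ of norm $(x,x)$, by Witt's theorem and Lemma~\ref{lem:lifting}. At the other primes the orbit of $x$ is open in its quadric. So the orbit of $x$ modulo $\fa$ has $\gg q^n$ elements, and $|H_x|\ll v_\fa$. Finally, $[H_x]\neq0$ for large $q$ by Lemma~\ref{lem:separation}.
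\end{proof}

\subsection{Integral cycles}\label{sec:cycles}

By a cycle we mean an integral $(n-1)$-current without boundary; see \cite{Sim83} for the facts below. Every homology class contains a cycle $\Sigma$ of least mass. By the monotonicity formula, its mass measure $\|\Sigma\|$ gives mass $\gg1$ to each unit ball centred on its support. Hence the $2$-neighbourhood of $\supp\Sigma$ has volume $\ll\mass(\Sigma)$.

The lift of $\Sigma$ to $\Hy^n$ bounds an integer valued function $u$ of locally bounded variation, with $|Du|=\|\Sigma\|$. Let $\alpha$ be the harmonic one-form on $M$ with the same periods as $u$. Up to sign it is Poincar\'e dual to $\Sigma$. It is non-zero if $[\Sigma]\neq0$, because $H^1(M,\Z)$ is torsion free. If $\Phi$ is a primitive of $\alpha$ on $\Hy^n$, then
\begin{equation}\label{eq:phi}
\varphi=\Phi-u
\end{equation}
descends to $M$, and $d\varphi=\alpha$ outside $\supp\Sigma$.

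\section{An uncertainty principle for alternating forms}\label{sec:uncertainty}

Let $R=\cO/\fa$. This is a finite principal ideal ring, and we fix an additive character $\psi$ which identifies $R$ with its dual. Let $\tau\lesssim1$ be the number of ideals of $R$. For $s\in R$ we put
\[
\nu(s)=|R/sR|=|\Ann(s)|,\qquad\text{so that}\qquad \E_{s\in R}\,\nu(s)\leq\tau .
\]
A vector in $R^m$ is \emph{primitive} if its coordinates generate $R$. Every vector is a multiple of a primitive one, and $\GL_m(R)$ is transitive on primitive vectors. Unless we write $\ell^2$, norms on finite sets refer to the uniform probability measure.

Let $\Alt_N(R)$ be the additive group of alternating forms $B$ on $R^N$. Its characters are indexed by $\bigwedge^2R^N$, with $u\wedge w$ corresponding to $B\mapsto\psi(B(u,w))$. Let $\cC$ be the set of decomposable bivectors $u\wedge w$. This section is devoted to the following statement.

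\begin{proposition}\label{prop:forms}
Let $h$ be a function on $\Alt_N(R)$ with $\|h\|=1$, whose support has density $\lesssim q^{-n}$. Suppose that $\sum_{\xi\in\cC}|\hat h(\xi)|^2\gtrsim1$. Then there are an ideal $\fd\mid\fa$ with $\Nm(\fd)\gtrsim q^{1/2}$, a primitive $u\in R^N$, and a fibre $Y$ of the map $B\mapsto B(u,\cdot)\bmod\fd$ such that $\|h1_Y\|\gtrsim1$.
\end{proposition}

\subsection{Waves}

Let $d\geq2$. We write $w_1,w_2\in R^d$ for the rows of a matrix $w\in R^{2\times d}$, and a dot for the standard pairing of vectors or matrices. A \emph{wave with $d$ columns} is a function on $R\times R^{2\times d}\times\Alt_d(R)$ of the form
\begin{equation}\label{eq:wave}
\phi(t,z,A)=\sum_{\lambda\in R^\times}\ \sum_{w\in R^{2\times d}}c(\lambda,w)\,\psi\big(\lambda(t+z\cdot w+w_1\cdot Aw_2)\big).
\end{equation}
For each fixed $A$ we have $\|\phi(\cdot,\cdot,A)\|=\|c\|_{\ell^2}=\|\phi\|$. Changes of basis in $R^d$ preserve the class of waves. If we freeze some columns of $z$, and all entries of $A$ in the corresponding rows and columns, we obtain a wave with fewer columns.

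For a set $X$ of pairs $(z,A)$, we call $X_A=\{z:(z,A)\in X\}$ its \emph{slices}. We will twice use that for orthogonal projections $\Pi_i$, the norm of $\sum\Pi_i$ equals the norm of the block matrix $(\Pi_i\Pi_j)_{i,j}$.

\begin{lemma}\label{lem:uncertainty}
Let $\phi$ be a wave with $d\geq2$ columns. If all slices of $X$ have at most $\eta q^d$ elements, then
\[
\|\phi1_X\|^2\leq\binom d2\,\tau\,\eta^{1/d}\,\|\phi\|^2 .
\]
\end{lemma}

\begin{proof}
First let $d=2$, so that $w_1\cdot Aw_2=a\det w$ with $a\in R$. Since $X$ does not involve $t$, we may treat each $\lambda$ separately. Let $U_a$ be the unitary operator that sends $c(\lambda,\cdot)$ to the corresponding function of $z$. The matrix entries of $U_aU_{a'}^*$ are
\[
q^{-4}\sum_w\psi\big(\lambda((z-z')\cdot w+(a-a')\det w)\big).
\]
Summing over $w_1$ first, we bound them by $q^{-2}\nu(a-a')^2$. Hence the projections $\Pi_a=U_a^*1_{X_a}U_a$ satisfy
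\[
\|\Pi_a\Pi_{a'}\|\leq\min\big(1,\eta\,\nu(a-a')^2\big)\leq\eta^{1/2}\nu(a-a').
\]
Schur's test gives $\|\E_a\Pi_a\|\leq\tau\eta^{1/2}$, as claimed.

For general $d$, an \emph{$(i,j)$-plane} is a set of matrices $z$ in which columns $i$ and $j$ are free and the others are fixed. Starting from $X_A$, we repeatedly pick a plane that contains at least one and at most $\eta^{2/d}q^2$ of the remaining points, and delete these points.

We claim that no point survives. The argument is the usual proof of Han's entropy inequality. Suppose a non-empty set $Y$ remains, and let $\zeta_1,\dots,\zeta_d$ be the columns of a uniformly random element of $Y$. Let $h_i$ be the entropy of $\zeta_i$ given $\zeta_1,\dots,\zeta_{i-1}$. Then $h_i+h_j$ is at least the entropy of $(\zeta_i,\zeta_j)$ given all other columns, which exceeds $\log(\eta^{2/d}q^2)$. Averaging over $i<j$ gives $\log|Y|=\sum h_i>\log(\eta q^d)$, a contradiction.

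So $X$ is a union of sets $X^{ij}$ whose slices meet every $(i,j)$-plane in at most $\eta^{2/d}q^2$ points. We estimate $\|\phi1_{X^{ij}}\|^2$ by freezing the other columns and applying the case $d=2$.
\end{proof}

\subsection{Nearly extremal waves}

For $\xi,\xi'\in R^2$ and $w\in R^{2\times d}$ we put
\[
[\xi,\xi']=\xi_1\xi_2'-\xi_2\xi_1'\in R,\qquad [\xi,w]=\xi_1w_2-\xi_2w_1\in R^d .
\]
Submodules $Z\subset R^2$ satisfy $|Z||Z^\perp|=q^2$ for this pairing. Every isotropic submodule lies in a \emph{Lagrangian} one, that is, one with $Z=Z^\perp$. We write $Z^d$ for the matrices with all columns in $Z$.

\begin{lemma}\label{lem:stability}
Let $d\geq3$ be fixed and let $\phi$ be a wave with $d$ columns and norm $1$. Suppose that $\|\phi1_X\|\gtrsim1$ for a set $X$ whose slices have size $\lesssim q^d$. Then there are a Lagrangian $Z$ and a matrix $w^0$ with
\[
\sum_{\lambda\in R^\times}\ \sum_{w\in w^0+Z^d}|c(\lambda,w)|^2\gtrsim1 .
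\]
\end{lemma}

\begin{proof}
\emph{Step 1: the projections of $z$ are concentrated.}
For each $A$, let $p_A$ be the probability distribution of $z$ with density $\E_t|\phi(t,z,A)|^2$. Let $\ell\in R^d$ be primitive. Let $X'$ be the set of $(z,A)\in X$ for which at most $\eta q^{d-1}$ points of $X_A$ share the value $z\ell\in R^2$. After a change of basis, $z\ell$ is the last column of $z$. Freezing it, Lemma~\ref{lem:uncertainty} gives $\|\phi1_{X'}\|^2\ll\tau\eta^{1/(d-1)}$. We choose $\eta\gtrsim1$ so that this is at most $\frac12\|\phi1_X\|^2$.

On each slice of $X\setminus X'$ the vector $z\ell$ takes $\lesssim q$ values. By Cauchy--Schwarz, the probability that two independent samples of $p_A$ give the same $z\ell$ is $\gtrsim1/q$ on average over $A$. Primitive vectors have density $\gg1$, so Parseval's identity on $R^2$ gives
\begin{equation}\label{eq:step1}
\sum_{\xi\in R^2}\E_{\ell\in R^d}\,\E_A\Big|\sum_zp_A(z)\psi(\xi\cdot z\ell)\Big|^2\gtrsim q .
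\end{equation}

\emph{Step 2: Heisenberg operators.}
For $\xi\in R^2$ and $(\ell,m)\in R^{2d}$ define a unitary operator on $\ell^2(R^\times\times R^{2\times d})$ by
\[
W_\xi(\ell,m)\,\delta_{\lambda,w}=\psi(m\cdot[\xi,w])\,\delta_{\lambda,\,w+\lambda^{-1}\xi\ell^{\mathsf T}} .
\]
Inserting \eqref{eq:wave} shows that the inner sum in \eqref{eq:step1} equals $\langle W_\xi(\ell,A\ell)c,c\rangle$. For fixed $\xi$, the map $W_\xi$ is a representation of the additive group $R^{2d}$. Thus
\[
W_\xi(v)=\sum_{o\in R^{2d}}\psi(o\cdot v)\,\Pi_{\xi,o}
\]
with mutually orthogonal projections $\Pi_{\xi,o}$. On the subspace belonging to $\lambda$ we have
\[
W_\xi(\ell,m)W_{\xi'}(\ell',m')=\psi\big(\lambda^{-1}[\xi,\xi'](m\cdot\ell'+m'\cdot\ell)\big)W_{\xi'}(\ell',m')W_\xi(\ell,m).
\]
So if $e$ lies in this subspace and in the range of $\Pi_{\xi',o'}$, then $o\mapsto\|\Pi_{\xi,o}e\|$ is constant on the cosets of $[\xi,\xi']R^{2d}$. It follows that
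\begin{equation}\label{eq:overlap}
\|\Pi_{\xi,o}\Pi_{\xi',o'}\|\leq\big|[\xi,\xi']R\big|^{-d}.
\end{equation}

Put $P_\xi(o)=\|\Pi_{\xi,o}c\|^2$ and $\kappa(\xi)=\sum_oP_\xi(o)^2$. Let $b=(b_1,b_2)$ be the difference of two independent samples of $P_\xi$. The term of $\xi$ in \eqref{eq:step1} is the expectation of
\[
\E_{\ell,A}\,\psi(b_1\cdot\ell+b_2\cdot A\ell)=\E_\ell\,\psi(b_1\cdot\ell)\,1_{b_2\wedge\ell=0}.
\]
In a basis with $b_2=(\beta,0,\dots,0)$, we see that this vanishes unless $b_1\in\beta R^d$, and that its only possible non-zero value is $|\beta R|^{1-d}$. So it lies between $0$ and $|Rb|^{-2}$. Moreover,
\[
|Rb|^{-2}\leq\sum_s\nu(s)^{-2}1_{sb=0},
\]
where $s$ runs through generators of the ideals of $R$. Since $W_{s\xi}(v)=W_\xi(sv)$, the probability that $sb=0$ is $\kappa(s\xi)$. The non-empty fibres of $\xi\mapsto s\xi$ have $\nu(s)^2$ elements. Hence the left side of \eqref{eq:step1} is at most $\tau\sum_\xi\kappa(\xi)$, and
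\begin{equation}\label{eq:step2}
\sum_{\xi\in R^2}\kappa(\xi)\gtrsim q .
\end{equation}

\emph{Step 3: a large family of nearly commuting operators.}
The terms with $P_\xi(o)<q^{-2}$ contribute at most $1$ to \eqref{eq:step2}. By pigeonholing, there are $\sigma\in(0,1]$ and a set $\cP$ of pairs $(\xi,o)$ such that all its $\xi$ have the same annihilator, $\sigma\leq P_\xi(o)<2\sigma$ on $\cP$, and $\sigma^2|\cP|\gtrsim q$.

Testing against $c$ shows that the block matrix $(\Pi_{\xi,o}\Pi_{\xi',o'})$ indexed by $\cP$ has norm at least $\sigma|\cP|$. Call $\xi$ and $\xi'$ \emph{close} if $|[\xi,\xi']R|\leq(2/\sigma)^{1/d}$. By \eqref{eq:overlap}, the entries for which $\xi,\xi'$ are not close form a matrix of norm at most $\sigma|\cP|/2$. For fixed $\xi,\xi'$, the submatrix indexed by $o,o'$ has norm at most $1$, because each of the two families of projections is orthogonal. By Schur's test, some $\xi$ occurring in $\cP$ is therefore close to at least $\sigma|\cP|/2\gtrsim q/\sigma$ distinct vectors $\xi'$ occurring in $\cP$.

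Choose a basis of $R^2$ of determinant one in which $\xi=(\beta,0)$. Each such $\xi'$ has the same annihilator as $\xi$, so it lies in $\beta R^2$. We pigeonhole on the annihilator $sR$ of $[\xi,\xi']$. This gives $s$ with $\nu(s)\leq(2/\sigma)^{1/d}$ such that $\gtrsim q/\sigma$ of the vectors $\xi'$ lie in
\[
Y=\{(y_1,y_2)\in\beta R^2:\ s\beta y_2=0\}.
\]
On the other hand, $|Y|\leq|\beta R|\,\nu(s\beta)\leq q\,\nu(s)$. Thus $\sigma^{-1}\lesssim\sigma^{-1/d}$, which means $\sigma\gtrsim1$. We conclude that
\begin{equation}\label{eq:step3}
\nu(s)\lesssim1,\qquad|Y|\lesssim q,\qquad\sum_{\xi'\in Y}\kappa(\xi')\gtrsim q .
\end{equation}
Note also that $sY$ is isotropic.

\emph{Step 4: the Lagrangian.}
Let $w,w'$ be independent samples of the distribution $\sum_\lambda|c(\lambda,w)|^2$. The second component of a sample of $P_{\xi'}$ is distributed like $[\xi',w]$. Hence $[\xi',w-w']=0$ with probability at least $\kappa(\xi')$. By \eqref{eq:step3}, with probability $\gtrsim1$ the submodule
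\[
\{\xi'\in Y:[\xi',w-w']=0\}
\]
has size $\gtrsim q$, and therefore index $\lesssim1$ in $Y$. The abelian group $Y$ has a bounded number of generators, so it has $\lesssim1$ subgroups of such index. One of them, say $Y'$, occurs with probability $\gtrsim1$.

The module $Z_0=sY'$ is isotropic, and $|Z_0|\geq|Y'|/\nu(s)^2\gtrsim q$. With probability $\gtrsim1$ we have $w-w'\in(Z_0^\perp)^d$, so some coset of $(Z_0^\perp)^d$ has probability $\gtrsim1$. If $Z$ is a Lagrangian containing $Z_0$, this coset is a union of $\lesssim1$ cosets of $Z^d$. One of these has the required property.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:forms}}

We sort the elements of $\cC$ by their annihilator $\fa'\mid\fa$. Those with annihilator $\fa'$ are the characters of $\Alt_N(R')$, where $R'=\cO/\fa'$, given by primitive decomposable bivectors over $R'$. We sort them further by choosing, for each $\fp\mid\fa'$, a coordinate that is a unit at $\fp$. This gives $\lesssim1$ classes, so the projection of $h$ to one class has norm $\gtrsim1$. Let $\phi$ be this projection, scaled to norm $1$.

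Permuting the basis separately at each prime, we may assume that the chosen coordinate is always that of $e_1\wedge e_2$. The frequencies of $\phi$ then have the form
\[
\lambda\,(e_1+w_1)\wedge(e_2+w_2),\qquad\lambda\in R'^\times,\quad w_1,w_2\in\textstyle\bigoplus_{i\geq3}R'e_i .
\]
So $\phi$ is a wave over $R'$ with $d=n-1\geq3$ columns. Here $t=B(e_1,e_2)$, while $z_1,z_2$ and $A$ are the restrictions of $B(\cdot,e_2)$, $B(e_1,\cdot)$ and $B$ to the last $d$ coordinates.

Put $q'=|R'|$. Since $|\langle\phi,h\rangle|\gtrsim1$, the restriction of $\phi$ to $\supp h$ has norm $\gtrsim1$. Hence, for a suitable $\theta\gtrsim1$, so does its restriction to the subset $\{|\phi|^2\geq\theta q^n\}$ of $\Alt_N(R')$. This set has density $\lesssim q^{-n}$. Its projection $X$ along $t$ therefore has slices of mean size
\[
\lesssim q'^{\,2d+1}q^{-n}=q'^{\,d}(q'/q)^n .
\]
Every $A$ carries the same $L^2$-mass of $\phi$. By Markov's inequality we can discard the largest slices, so that this bound holds for all slices and still $\|\phi1_X\|\gtrsim1$. Lemma~\ref{lem:uncertainty} now shows that $q'\gtrsim q$, and Lemma~\ref{lem:stability} provides $Z$ and $w^0$ over $R'$.

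Put $e_i'=e_i+w_i^0$ for $i=1,2$. For $w\in Z^d$ we have $w_1\wedge w_2=0$, because $Z$ is isotropic. Thus $\hat h$ has $\ell^2$-mass $\gtrsim1$ on the subgroup
\[
\Xi=\{\lambda\,e_1'\wedge e_2'+e_1'\wedge w_2+w_1\wedge e_2':\ \lambda\in R',\ w\in Z^d\},
\]
which has order $q'^{\,n}$. Let $Y$ run through the cosets of the annihilator of $\Xi$ in $\Alt_N(R)$. By Parseval, Cauchy--Schwarz and the bound on $\supp h$,
\[
1\lesssim\sum_{\xi\in\Xi}|\hat h(\xi)|^2=q'^{\,n}\sum_Y|\E(h1_Y)|^2\lesssim\max_Y\|h1_Y\|^2 .
\]

The module $Z$ has order $q'$ and two generators. So it contains an element $\beta\cdot(a_1,a_2)$, with $(a_1,a_2)$ primitive, whose annihilator $\fd$ has norm at least $q'^{\,1/2}$. The vector $u=a_2e_1'-a_1e_2'$ is primitive, and $\beta u\wedge R'^N\subset\Xi$. Hence $B(u,\cdot)\bmod\fd$ is constant on each $Y$. Lifting $u$ to a primitive vector of $R^N$ completes the proof. \qed

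\section{Functions on the covering group}\label{sec:group}

\subsection{Cayley coordinates}

Let $\fp^k\|\fa$ with $k\geq1$. Let $\fk_\fp$ be the lattice of skew-adjoint $A$ with $(AL_\fp,L_\fp)\subset\fp^{m_\fp}$. Here $m_\fp=0$ for good $\fp$, and $m_\fp$ is a large constant for bad $\fp$. Dividing the form $(A\,\cdot,\cdot)$ by a generator of $\fp^{m_\fp}\cO_\fp$ identifies $\fk_\fp/\fp^k\fk_\fp$ with $\Alt_N(\cO/\fp^k)$. Put
\[
\Omega_\fp=\{A\in\fk_\fp:\ 1-A\in\GL(L_\fp),\ \cay(A)\in K_\fp\}.
\]

For the Haar probability measures, $\Omega_\fp$ has measure $\gg1$, and $\cay\colon\Omega_\fp\to K_\fp$ is injective and multiplies measures by a constant $\asymp1$. For bad $\fp$ this follows from the inverse function theorem, and $\Omega_\fp=\fk_\fp$. For good $\fp$, the Cayley transform and its inverse preserve congruences modulo every $\fp^j$. Moreover, $1-A$ is invertible outside a set of measure $O(1/\Nm(\fp))$. Comparing orders modulo $\fp$, the Cayley transforms of these $A$ cover all but a proportion $O(1/\Nm(\fp))$ of $\SO(L_\fp)$, and hence at least half of $K_\fp$.

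In both cases $\Omega_\fp$ is a union of classes modulo $\fp\fk_\fp$, and $\cay(A)\bmod\fp^k$ depends only on $A\bmod\fp^k\fk_\fp$.

Let $\cF_\fp$ be the span of the functions on $K_\fp/K_\fp(k)$ which are left invariant under $K_{\fp,x}$ for some primitive $x\in L_\fp$.

\begin{lemma}\label{lem:extension}
There is a linear map $f\mapsto\tilde f$ from $\cF_\fp$ to the functions on $\Alt_N(\cO/\fp^k)$ with decomposable frequencies, such that $\tilde f=f\circ\cay$ on $\Omega_\fp$ and $\|\tilde f\|\ll(k+1)^2\|f\|$.
\end{lemma}

\begin{proof}
For bad $\fp$ we take $\tilde f=f\circ\cay$. By Lemma~\ref{lem:lifting}, $f$ is a linear combination of indicator functions of conditions $gy\equiv x\bmod\fp^j$. For $g=\cay(A)$ such a condition reads $A(x+y)\equiv x-y\bmod\fp^j$. Its indicator function only involves characters attached to bivectors $(x+y)\wedge w$. This proves the lemma for bad primes.

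Let $\fp$ be good. We write $f=\sum_{j=0}^kf_j$, where $f_0$ is constant, and $f_j$ is invariant under $K_\fp(j)$ with mean zero on the cosets of $K_\fp(j-1)$. These subgroups are normal, so $f_j\in\cF_\fp$. It suffices to treat $f=f_j$ with $j\geq1$ and to obtain the bound $\ll(j+1)\|f\|$. Put $Q=\Nm(\fp)^j$. By Lemma~\ref{lem:lifting}, $f$ is a sum of matrix coefficients of the permutation representation $\omega$ of $K_\fp$ on $\C[L/\fp^jL]$.

We claim that an irreducible constituent $\pi$ of $\omega$ of multiplicity $m_\pi$ satisfies
\begin{equation}\label{eq:dimension}
\dim\pi\leq(j+1)^2Q^{N-3}m_\pi .
\end{equation}
The same space carries the Weil representation of $\SL_2(\cO/\fp^j)$, which we may regard as a representation of a finite central extension. It is generated by the Fourier transform and by multiplications with the functions $\psi(a(y,y))$, so it commutes with $K_\fp$. Its character at $\gamma$ has absolute value $\fix(\gamma)^{N/2}$, where $\fix(\gamma)\leq Q^2$ is the number of fixed vectors of $\gamma$ in $(\cO/\fp^j)^2$. This is Howe's formula, proved for all abelian groups of odd order in \cite[Theorem 8.1]{Pra09}.

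Let $\pi'$ be an irreducible constituent of the multiplicity space of $\pi$. Then $\dim\pi'\leq m_\pi$, and $\pi'$ occurs at least $\dim\pi$ times in the Weil representation. Hence
\[
\dim\pi\leq m_\pi\,\E_\gamma\fix(\gamma)^{N/2}\leq m_\pi\,Q^{N-4}\,\E_\gamma\fix(\gamma)^2 .
\]
The last mean is the number of orbits on pairs of vectors. The first vector of a pair can be moved to one of $j+1$ vectors on the first axis. The upper unipotent matrices fix it and leave at most $(j+1)Q$ classes for the second vector. This proves \eqref{eq:dimension}.

Write $f(g)=\sum_\pi\tr(T_\pi\pi(g))$, so that $\|f\|^2=\sum\|T_\pi\|_{\mathrm{HS}}^2/\dim\pi$. Placing $T_\pi/m_\pi$ on each copy of $\pi$ in $\omega$ and using \eqref{eq:dimension}, we obtain
\[
f(g)=\sum_{y\in L/\fp^jL}a(y,gy),\qquad\sum_{y,y'}|a(y,y')|^2\leq(j+1)^2Q^{N-3}\|f\|^2 .
\]
Expand $a(u-v,u+v)=\sum_wb(u,w)\psi((v,w))$, with $\psi$ now a generating character of $\cO/\fp^j$. By \eqref{eq:cayley} and Parseval, for $A\in\Omega_\fp$,
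\[
f(\cay(A))=\sum_{u,w}b(u,w)\psi((Au,w)),\qquad\sum_{u,w}|b(u,w)|^2\leq(j+1)^2Q^{-3}\|f\|^2 .
\]

Let $f^*$ be the part of this sum with $u\wedge w\not\equiv0\bmod\fp$, regarded as a function on all of $\fk_\fp$. Each such bivector comes from $|\SL_2(\cO/\fp^j)|\leq Q^3$ pairs, so $\|f^*\|\leq(j+1)\|f\|$. The remaining part depends only on $A\bmod\fp^{j-1}$.

If $j\geq2$, both $f\circ\cay$ and $f^*$ have mean zero on each class modulo $\fp^{j-1}$ in $\Omega_\fp$. So the remaining part vanishes on $\Omega_\fp$, and we take $\tilde f=f^*$. If $j=1$, it is a constant. This constant is $\ll\|f\|$, since it equals $f\circ\cay-f^*$ on a set of measure $\gg1$, and we add it to $f^*$.
\end{proof}

\subsection{Concentration on a coset}

\begin{theorem}\label{thm:group}
Let $f\neq0$ be a sum of functions on $G$, each left invariant under some $\Gamma_x$ with $(x,x)>0$. Suppose that $\|f1_S\|\gtrsim\|f\|$ for a set $S\subset G$ with $|S|\lesssim v_\fa$. Then there are an ideal $\fd\mid\fa$ with $\Nm(\fd)\gtrsim q^{1/2}$ and primitive vectors $y,y'\in L/\fd L$ such that
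\[
\sum_{g\in G,\ gy=y'}|f(g)|^2\gtrsim\sum_{g\in G}|f(g)|^2 .
\]
\end{theorem}

\begin{proof}
Normalize $\|f\|=1$, and let $\Omega\subset\Alt_N(R)$ be the image of $\prod_{\fp\mid\fa}\Omega_\fp$. Push the uniform probability measure, restricted to $\Omega$, forward to $G$ by the Cayley transform. The resulting measure has total mass $\gtrsim1$, and its density with respect to the uniform measure on $G$ is $\lesssim1$. Averaging over $g_0\in G$, we find $g_0$ such that
\[
h(A)=1_\Omega(A)\,(f1_S)(\cay(A)g_0)
\]
has norm $\gtrsim1$. The support of $h$ has density $\lesssim|S|/|G|\lesssim q^{-n}$.

The function $g\mapsto f(gg_0)$ on the image of $K$ lies in $\bigotimes_{\fp\mid\fa}\cF_\fp$. The tensor product of the maps of Lemma~\ref{lem:extension} sends it to a function $\tilde f$ with frequencies in $\cC$, such that $\|\tilde f\|\lesssim1$ and $\langle\tilde f,h\rangle=\|h\|^2$. So Proposition~\ref{prop:forms} applies to $h/\|h\|$.

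On the fibre that it provides, $Au$ is congruent to a fixed vector $u'$ modulo $\fd L$. By \eqref{eq:cayley}, for $A\in\Omega$ in this fibre, $\cay(A)$ maps the primitive vector $u-u'$ to $u+u'$ modulo $\fd L$. We take $y=g_0^{-1}(u-u')$ and $y'=u+u'$.
\end{proof}

\section{Harmonic forms dual to small cycles}\label{sec:harmonic}

In this section and the next, $\Sigma$ is a cycle of least mass in a non-zero homology class, and we assume that
\begin{equation}\label{eq:small}
\mass(\Sigma)\lesssim v_\fa .
\end{equation}
We use $\alpha$, $\Phi$, $u$ and $\varphi$ from Section~\ref{sec:cycles}. Norms without subscript are $L^2$-norms for the Riemannian measure on $M$.

\subsection{Concentration on a small set}

\begin{lemma}\label{lem:small}
After adding a constant to $\Phi$, there are a closed set $E\supset\supp\Sigma$ and a Lipschitz function $\varphi_0$ on $M$, equal to $\varphi$ outside $E$, such that
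\[
\vol(E)\ll\mass(\Sigma),\qquad\|\varphi_0\|\ll\|\alpha\|,\qquad\|\alpha1_E\|\geq\tfrac13\|\alpha\| .
\]
\end{lemma}

\begin{proof}
We arrange that $0$ is a median of $\varphi$. Let $S$ be the closed $2$-neighbourhood of $\supp\Sigma$. Let $\chi\colon M\to[0,1]$ be $1$-Lipschitz, equal to $0$ near $\supp\Sigma$ and to $1$ outside $S$. Let $C$ be the constant in the first inequality of \eqref{eq:poincare}.

We have $\vol(S)=o(\vol(M))$. Outside $\supp\Sigma$ the level sets of $\varphi$ are null sets, since $\alpha$ is analytic and non-zero. So there is $b>0$ for which $\{|\varphi|\geq b\}\setminus S$ has volume $4C^2\vol(S)$. Put
\[
E=S\cup\{|\varphi|\geq b\},\qquad\varphi_0=\chi\cdot\max(-b,\min(\varphi,b)).
\]
Then $0$ is a median of $\varphi_0$, and
\[
2Cb\vol(S)^{1/2}\leq\|\varphi_0\|\leq C\|d\varphi_0\|\leq C\big(\|\alpha\|+b\vol(S)^{1/2}\big).
\]
Hence $b\vol(S)^{1/2}\leq\|\alpha\|$, $\|d\varphi_0\|\leq2\|\alpha\|$ and $\|\varphi_0\|\leq2C\|\alpha\|$. The form $\alpha-d\varphi_0$ vanishes outside $E$, and $\alpha$ is coclosed. Therefore
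\[
\|\alpha\|^2=\langle\alpha,\alpha-d\varphi_0\rangle\leq3\|\alpha\|\,\|\alpha1_E\| .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:coset}
There are a point $z$ in a fixed compact subset of $\Hy^n$, an ideal $\fd\mid\fa$ with $\Nm(\fd)\gtrsim q^{1/2}$, and primitive $y,y'\in L/\fd L$ such that
\[
\sum_{g\in G,\ gy=y'}|\alpha(gz)|^2\gtrsim\|\alpha\|^2 .
\]
\end{lemma}

\begin{proof}
By elliptic regularity, $|\alpha|^2$ at a point is bounded by a constant times its integral over the unit ball around that point. Hence $\sum_{g\in G}|\alpha(gz)|^2\ll\|\alpha\|^2$ for all $z$.

Let $z$ vary in a compact fundamental domain of $\Gamma$, and put $S_z=\{g:gz\in E\}$. The integral of $|S_z|$ is $\vol(E)$, and the integral of $\sum_{g\in S_z}|\alpha(gz)|^2$ is at least $\|\alpha\|^2/9$. By Markov's inequality and the uniform upper bound, some $z$ satisfies
\[
|S_z|\ll\vol(E)\lesssim v_\fa,\qquad\sum_{g\in S_z}|\alpha(gz)|^2\gg\|\alpha\|^2 .
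\]
For a suitable unit tangent vector $e$ at $z$, the function $f(g)=(g^*\alpha)(e)$ then has $\sum_{S_z}|f|^2\gg\|\alpha\|^2$.

By Theorem~\ref{thm:BMM}, $\alpha$ is a linear combination of the harmonic duals of hypersurfaces $H_x$. The harmonic dual of $H_x$ is invariant under $\Gamma_x$. So Theorem~\ref{thm:group} applies to $f$.
\end{proof}

\subsection{Concentration near hypersurfaces}

We put $T=\frac13\log q$.

\begin{proposition}\label{prop:tubes}
There are hypersurfaces $H_1,\dots,H_l$ of the form $H_x$, whose tubes of radius $T$ are embedded and pairwise disjoint, and a number $r_0=o(\log q)$ with $r_0\geq1$, such that the integral of $|\alpha|^2$ over their tubes of radius $r_0$ is $\gtrsim\|\alpha\|^2$.
\end{proposition}

\begin{proof}
We start from a mean value inequality; compare \cite{BD17} for $n=3$. On the sphere of radius $r$ about a point $p$, the component of $\Phi$ in the spherical harmonics of degree one is $\theta\mapsto a(r)\alpha_p(\theta)$, where
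\[
(\sinh^{n-1}(r)\,a')'=(n-1)\sinh^{n-3}(r)\,a,\qquad a(0)=0,\quad a'(0)=1 .
\]
The function $a$ is positive and increasing for $r>0$. Integration by parts on the sphere gives $a(r)|\alpha(p)|\ll\sinh^{2-n}(r)\int_{\partial B(p,r)}|\alpha|$. Hence
\begin{equation}\label{eq:mean}
|\alpha(p)|\ll e^{-(n-2)\rho}\int_{B(p,\rho)}|\alpha|\qquad(\rho\geq2).
\end{equation}

Let $z,\fd,y,y'$ be as in Lemma~\ref{lem:coset}, and put
\[
\Lambda=\{\gamma\in\Gamma:\gamma y=y\},\qquad\Lambda_\rho=\{\gamma\in\Lambda:\dist(z,\gamma z)\leq2\rho\}.
\]
For $g\in G$ with $gy=y'$, let $b_g$ be the push-forward to $M$ of the indicator function of a ball of radius $\rho$ about a lift of $gz$. Each row of the Gram matrix of the functions $b_g$ has sum
\[
\sum_{\gamma\in\Lambda_\rho}\vol\big(B(z,\rho)\cap B(\gamma z,\rho)\big).
\]
The intersection lies in a ball of radius $\rho-\frac12\dist(z,\gamma z)+O(1)$ about the midpoint. So Lemma~\ref{lem:coset}, \eqref{eq:mean} and Schur's test give
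\begin{equation}\label{eq:count}
e^{-(n-3)\rho}\sum_{\gamma\in\Lambda_\rho}e^{-(n-1)\dist(z,\gamma z)/2}\gtrsim1,
\end{equation}
uniformly in $\rho\geq2$.

Let $U\subset V$ be the space of vectors fixed by all of $\Lambda_\rho$. It is non-degenerate, since $V$ is anisotropic. If $U$ contains a negative vector, then $\Lambda_\rho$ fixes a point and has bounded size. If $U$ is positive definite of dimension at least two, then $\Lambda_\rho$ preserves a copy of $\Hy^{n-2}$. Projecting $z$ to it, we see that $\ll e^{(n-3)s}$ elements of $\Lambda_\rho$ move $z$ by at most $s$.

In either case the left side of \eqref{eq:count} is $\ll\rho(e^{-(n-3)\rho}+e^{-2\rho})\ll\rho e^{-\rho}$. We can choose $\rho=o(\log q)$ so large that this contradicts \eqref{eq:count}. For this $\rho$, the space $U$ is zero or a positive line.

Fix a basis of $V$ contained in $L$. The matrices $\gamma-1$ with $\gamma\in\Lambda_\rho$ have bounded denominators, and all conjugates of their entries are $\lesssim1$. Their common kernel is $U$, and they annihilate $y$ modulo $\fd L$. Apply Cramer's rule to a maximal independent set of their rows. This gives a non-zero $\Delta\in\cO$, a vector $x\in L$ spanning $U$, and $t\in\cO$ with
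\[
\Delta y\equiv tx\bmod\fd L,
\]
where all conjugates of $\Delta$ and of the coordinates of $x$ are $\lesssim1$.

Recall that $y$ is primitive. If $x=0$, then $\fd$ divides $\Delta$, which is impossible by size. So $(x,x)>0$. Likewise, the ideal $(t,\fd)$ divides $\Delta$. Hence $\fd'=\fd/(t,\fd)$ has norm $\gtrsim q^{1/2}$, and $\gamma x\equiv x\bmod\fd'L$ for all $\gamma\in\Lambda$.

Consider the vectors $\gamma x$ with $\gamma\in\Gamma$ and $\gamma y=y'$. They form a $\Gamma(\fa)$-invariant set and are mutually congruent modulo $\fd'L$. By Lemma~\ref{lem:separation}, the hyperplanes of any two of them are at distance at least $(1-o(1))\log q>2T$. So they descend to hypersurfaces $H_i$ with disjoint embedded tubes of radius $T$.

Finally, $(x,x)\gtrsim1$, because $(x,x)$ is a non-zero integer of $F$ whose conjugates are $\lesssim1$. Thus $\dist(z,D_x)=o(\log q)$. With $r_0=\dist(z,D_x)+1$, the tubes of radius $r_0$ contain the unit balls about all points $gz$ with $gy=y'$. Lemma~\ref{lem:coset} and elliptic regularity complete the proof.
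\end{proof}

\section{Hypersurfaces of least volume}\label{sec:systoles}

\subsection{Estimates in a tube}

Let $H=H_x$ have an embedded tube of radius $T$, with coordinates $(p,r)\in H\times(-T,T)$. For $0<\rho\leq T$ we put
\[
\cE(\rho)=\int_{|r|<\rho}|\alpha|^2,\qquad m(\rho)=\|\Sigma\|(\{|r|<\rho\}).
\]
Using a lift of the tube to $\Hy^n$, we define functions on $H$ by
\[
J_\rho(p)=\Phi(p,\rho)-\Phi(p,-\rho),\qquad I_\rho(p)=u(p,\rho)-u(p,-\rho).
\]
For almost every $\rho$, the integer $I_\rho(p)$ is the intersection number of $\Sigma$ with the normal segment through $p$. We tacitly avoid the null set of $\rho$ at which the standard slicing properties of $u$ fail. Let $\bar J_\rho$ be the mean of $J_\rho$, and let $j_\rho\in\Z$ be a median of $I_\rho$.

The normal and tangential parts of $Du$ give
\begin{align}
\int_H|I_\rho|&\leq\int_{|r|<\rho}\cosh^{1-n}(r)\,d\|\Sigma\|,\label{eq:normal}\\
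\sum_\pm|Du(\cdot,\pm\rho)|(H)&\leq\cosh^{2-n}(\rho)\,m'(\rho).\label{eq:tangential}
\end{align}
Let $\alpha_\pm$ be the pull-backs of $\alpha$ under $p\mapsto(p,\pm\rho)$. Then $dJ_\rho=\alpha_+-\alpha_-$ and
\begin{equation}\label{eq:boundary}
\cosh^{n-3}(\rho)\sum_\pm\|\alpha_\pm\|^2_{L^2(H)}\leq\cE'(\rho).
\end{equation}
Applying \eqref{eq:poincare} on $H$, we obtain
\begin{equation}\label{eq:constant}
\int_H|I_\rho-j_\rho|\ll e^{-(n-2)\rho}m'(\rho),\qquad\int_H|J_\rho-\bar J_\rho|^2\ll e^{-(n-3)\rho}\cE'(\rho).
\end{equation}

\begin{lemma}\label{lem:energy}
There is a constant $c_0>0$ such that, for $1\leq r_0\leq\rho<T$,
\[
\cE(r_0)\ll\bar J_\rho^{\,2}\,|H|+e^{-c_0(\rho-r_0)}\cE(\rho).
\]
\end{lemma}

\begin{proof}
Fix a smooth function $\theta(r)$ which is $0$ for $r\leq-1$ and $1$ for $r\geq1$. On $\{|r|\leq\rho\}$ consider the form
\[
\beta=(1-\theta)\alpha_-+\theta\alpha_++J_\rho\,d\theta .
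\]
The difference $\alpha-\beta$ is the differential of $\Phi(p,r)-\Phi(p,-\rho)-\theta(r)J_\rho(p)$. This function is well defined on the tube and vanishes for $r=\pm\rho$. As $\alpha$ is coclosed, $\cE(\rho)\leq\int|\beta|^2$. By \eqref{eq:boundary} and \eqref{eq:constant}, and since $n>3$,
\[
\cE(\rho)\ll\cE'(\rho)+\int_HJ_\rho^2\ll\cE'(\rho)+\bar J_\rho^{\,2}|H| .
\]

The flux $\cosh^{n-1}(r)\int_H\partial_r\Phi(\cdot,r)$ does not depend on $r$, so $|\bar J_\rho|$ is non-decreasing in $\rho$. Therefore $\cE(s)-C\bar J_\rho^{\,2}|H|\leq C\cE'(s)$ for $1\leq s\leq\rho$, with a constant $C$. Integrating this inequality from $r_0$ to $\rho$ gives the lemma.
\end{proof}

\begin{proposition}\label{prop:crossing}
Under the assumption \eqref{eq:small}, there are a hypersurface $H=H_x$ with an embedded tube of radius $T$ and a radius $\rho\in(T/2,T)$ such that
\[
j_\rho\neq0,\qquad m'(\rho)\leq m(T)-m(T/2),\qquad m'(\rho)=o\big(m(\rho)+|H|\big).
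\]
\end{proposition}

\begin{proof}
Take the hypersurfaces $H_i$ of Proposition~\ref{prop:tubes}, and $E,\varphi_0$ from Lemma~\ref{lem:small}. For each $H=H_i$ consider the four functions of $\rho$
\[
m'(\rho),\qquad\cE'(\rho),\qquad\int_{|r|=\rho}\varphi_0^2,\qquad\int_{|r|=\rho}1_E .
\]
By Markov's inequality, each of them is at most its own integral over $(T/2,T)$, outside a set of measure at most $1$. Similarly, outside a set of measure at most $T/4$,
\[
\frac{m'(\rho)}{m(\rho)+|H|}\leq\frac4T\log\Big(1+\frac{\mass(\Sigma)}{|H|}\Big).
\]
The right side is $o(1)$ by \eqref{eq:small} and Lemma~\ref{lem:volumes}. We choose $\rho=\rho_i\in(T/2,T)$ satisfying all five bounds. It remains to show that $j_{\rho_i}\neq0$ for some $i$.

Suppose that all these integers vanish. By \eqref{eq:constant} and the choice of $\rho$, the set of $p\in H_i$ for which $I_\rho(p)\neq0$ or one of the points $(p,\pm\rho)$ lies in $E$ has volume
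\[
\ll e^{-T}\mass(\Sigma)=o(|H_i|).
\]
For all other $p$, equation \eqref{eq:phi} gives $J_\rho(p)=\varphi_0(p,\rho)-\varphi_0(p,-\rho)$. We integrate over these $p$ and use the second estimate in \eqref{eq:constant}. This yields
\[
\bar J_\rho^{\,2}\,|H_i|\ll e^{-T/2}\int_{H_i\times(-T,T)}\big(|\alpha|^2+\varphi_0^2\big).
\]
Insert this in Lemma~\ref{lem:energy} and sum over the disjoint tubes. Since $\|\varphi_0\|\ll\|\alpha\|$ and $r_0=o(T)$, the energy of $\alpha$ in the tubes of radius $r_0$ is $\ll q^{-c_1}\|\alpha\|^2$ for a constant $c_1>0$. This contradicts Proposition~\ref{prop:tubes}.
\end{proof}

\subsection{The systole}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:growth}]
Take any sequence of ideals with $q\to\infty$, and for each of them a homologically non-trivial cycle $\Sigma$ of mass $\sys_{n-1}(M)$. It suffices to show that $\Sigma$ is eventually an embedded $H_x$. By Lemma~\ref{lem:volumes}, condition \eqref{eq:small} holds.

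Let $H$ and $\rho$ be given by Proposition~\ref{prop:crossing}. By \eqref{eq:normal} and \eqref{eq:constant},
\[
|H|\leq|j_\rho|\,|H|\leq\int_H|I_\rho|+\int_H|I_\rho-j_\rho|\leq\int_{|r|<T}\Big(\cosh^{1-n}(r)+Ce^{-T}1_{|r|\geq T/2}\Big)\,d\|\Sigma\|
\]
with a constant $C$. For large $q$ the integrand equals $1$ on $H$ and is strictly less than $1$ elsewhere. On the other hand, $[H]\neq0$ by Lemma~\ref{lem:separation}, so $\mass(\Sigma)\leq|H|$.

It follows that $\Sigma$ is supported on $H$ and has mass $|H|$. The constancy theorem gives $\Sigma=\pm H$, which proves Theorem~\ref{thm:main}. Theorem~\ref{thm:growth} now follows from Lemma~\ref{lem:volumes} and \eqref{eq:volume}.
\end{proof}

\subsection{Classes above the systole}

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
Let $\Sigma$ satisfy \eqref{eq:small}, and let $H$, $\rho$ and $j=j_\rho$ be as in Proposition~\ref{prop:crossing}. In every lift of the tube of radius $\rho$, replace $u(p,r)$ by $u(p,\rho)$ for $r>0$ and by $u(p,-\rho)$ for $r<0$. The new function has the same periods as $u$, so it defines a cycle $\Sigma'$ homologous to $\Sigma$.

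With a suitable orientation of $H$, the multiplicity of $\Sigma'$ along $H$ is $I_\rho$. By \eqref{eq:tangential}, its mass in the rest of the tube of radius $\rho$ is $\ll m'(\rho)$. So \eqref{eq:normal} and \eqref{eq:constant} give
\[
\mass(\Sigma'-jH)\leq\mass(\Sigma)-m(\rho)+O(m'(\rho)),\qquad|j|\,|H|\leq m(\rho)+O(m'(\rho)).
\]
Since $j\neq0$ and $m'(\rho)=o(m(\rho)+|H|)$, we obtain
\[
\mass(\Sigma'-jH)\leq\mass(\Sigma)-(1-o(1))\,|j|\,|H| .
\]

This holds along every sequence satisfying \eqref{eq:small}. Consequently there are $\delta>0$ and $q_0$ with the following property. If $q\geq q_0$ and $a\neq0$ satisfies $\mass(a)\leq\sys_{n-1}(M)^{1+\delta}$, then
\[
\mass(a-j[H])\leq\mass(a)-\frac{|j|\,|H|}{1+\eps}
\]
for some embedded $H=H_x$ and some integer $j\neq0$. Indeed, otherwise we could choose counterexamples with $\delta\to0$ and $q\to\infty$, and these would satisfy \eqref{eq:small}.

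We apply this property repeatedly. Each step lowers the mass by $\gg v_\fa$, so the process ends at the zero class. Adding the inequalities proves the theorem.
\end{proof}

\begin{remark}
The hypothesis $n\geq4$ enters in Theorem~\ref{thm:BMM}, in Lemma~\ref{lem:stability}, and through the factors $e^{-(n-3)\rho}$. The proof also needs integer coefficients, since it passes to a harmonic form. It therefore gives no information on systoles modulo $2$ or on absolute systoles, and it does not address the dimensions $2\leq k\leq n-2$.
\end{remark}

\end{document}
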